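\documentclass[reqno]{amsart}
\usepackage[scale=0.75, centering, headheight=14pt]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[citecolor=blue,colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\eps{\varepsilon}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\hO{\widehat O}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Rough Euler flows as inviscid limits]{Every admissible solution of the two-dimensional Euler equations is an inviscid limit}
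\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a weak solution of the Euler equations on $\T^2$ is a vanishing viscosity limit of smooth solutions of the unforced Navier--Stokes equations, with initial data converging strongly in $L^2$, if and only if its energy never exceeds the initial one. It is a strong limit of smooth Euler flows if and only if its energy is constant. In particular, Onsager's exponent $1/3$ remains sharp among inviscid limits, in two and in three dimensions. The proof rests on a shadowing theorem in which one fast vortex dipole supplies an arbitrary small Reynolds stress.
\end{abstract}

\maketitle

\section{Introduction}

On the torus $\T^2=\R^2/\Z^2$ we study the incompressible Euler equations
\begin{equation}\label{E}
\left\{\begin{array}{l}
\partial_t u+\diver(u\otimes u)+\nabla p=0\\
\diver u=0
\end{array}\right.\qquad\mbox{in }(0,T)\times\T^2
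\end{equation}
and their approximation by the Navier--Stokes equations with viscosity $\nu>0$ and no force,
\begin{equation}\label{NS}
\partial_t u^\nu+\diver(u^\nu\otimes u^\nu)+\nabla p^\nu=\nu\Delta u^\nu,\qquad \diver u^\nu=0 .
\end{equation}

Onsager \cite{On} proposed rough solutions of the Euler equations as a description of turbulence at infinite Reynolds number. They conserve energy above the H\"older exponent $1/3$ \cite{CET}, and may fail to do so below it, by the theorems of Isett \cite{Is18} in three dimensions and of Giri and Radu \cite{GR} in two. They also have some hidden structure. By comparing them with their mollifications, Colombo, De Rosa and Forcella \cite{CDF} showed that Besov regularity in space passes to the time variable and doubles for the pressure, extending \cite{Is13,CD}.

A mollification, however, solves the equations only up to an error. Onsager's proposal requires rough solutions to be limits of \emph{exact} viscous flows. Following \cite{CLLS}, we call a weak solution \emph{physically realizable} if it is a weak limit, as $\nu\to0$, of smooth solutions of \eqref{NS} whose initial data converge strongly in $L^2$. Bru\`e and De Lellis \cite[Section 2]{BD} point out that it is open whether any solution obtained by convex integration is a classical vanishing viscosity limit. The related problem of describing the weak limits of smooth flows goes back to DiPerna and Majda \cite{DM}.

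We determine all these limits on $\T^2$. Let $C_w$ be the set of weakly continuous maps from $[0,T]$ to the divergence-free fields in $L^2(\T^2)$. Convergence in $C_w$ means boundedness in $L^\infty_tL^2_x$ and convergence in $C_tH^{-1}_x$. Weak solutions are always taken in $C_w$. We call $u\in C_w$ a \emph{subsolution with energy at most $E$} if
\begin{equation}\label{ER}
\partial_t u+\diver(u\otimes u+R)+\nabla p=0
\end{equation}
in distributions, for a weakly measurable family $R(t)$ of measures with values in the positive semidefinite symmetric matrices, and $\int|u(t)|^2+\int\tr R(t)\le2E$ for almost every $t$.

\begin{theorem}\label{t:main}
Let $T<\infty$, $u\in C_w$ and $E\geq0$. The following are equivalent:
\begin{itemize}
\item[$(i)$] $u$ is a subsolution with energy at most $E$;
\item[$(ii)$] there are smooth solutions $u_n$ of \eqref{E} with $u_n\to u$ in $C_w$ and $\frac12\|u_n(0)\|_{L^2}^2\to E$;
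\item[$(iii)$] there are smooth solutions $u^\nu$ of \eqref{NS}, for $\nu\in(0,1)$, with $u^\nu\to u$ in $C_w$ and $\frac12\|u^\nu(0)\|_{L^2}^2\to E$ as $\nu\to0$.
\end{itemize}
If they hold and $u$ is a weak solution of \eqref{E}, the approximations can be chosen to converge also strongly in $L^q((0,T)\times\T^2)$ for every $q<2$.
\end{theorem}

For weak solutions, the energy is therefore the only obstruction.

\begin{corollary}\label{c:main}
The following statements hold.
\begin{itemize}
\item[$(i)$] A weak solution $u$ of \eqref{E} is physically realizable if and only if it is admissible, that is, $\|u(t)\|_{L^2}\le\|u(0)\|_{L^2}$ for every $t$.
\item[$(ii)$] The closure in $C([0,T];L^2(\T^2))$ of the set of smooth solutions of \eqref{E} is the set of weak solutions with constant energy.
\item[$(iii)$] For $n\in\{2,3\}$ and every $\theta\in(0,1/3)$ there are $T>0$ and a physically realizable Euler flow $u\in C^\theta([0,T]\times\T^n)$ with $u(0)\neq0$ and $u(T)=0$.
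\end{itemize}
\end{corollary}

The closest earlier results relax the notion of approximating solution. Sz\'ekelyhidi and Wiedemann \cite{SW} generate measure-valued solutions by \emph{weak} solutions of the Euler equations. Buckmaster and Vicol \cite{BV} obtain H\"older Euler flows on $\T^3$ as limits of weak solutions of the Navier--Stokes equations which are not known to be of Leray--Hopf type. The smooth viscous flows of \cite{BD} are driven by a force. On the rigid side, physically realizable planar flows conserve energy under $L^q$ assumptions on the initial vorticity, $q>1$ \cite{CLLS}, and the Euler equations are well posed for generic data in $L^2(\T^2)$ \cite{Ga}.

The main ingredient of Theorem \ref{t:main} is a shadowing result. An approximate solution with gradient of size $M$ may separate from the exact solution with the same datum at the rate $e^{Mt}$. If the datum is allowed to change, the loss is only $\log M$.

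\begin{theorem}\label{t:shadow}
There are absolute constants $\eps_0,C_*>0$ with the following property. Let $0<\eps\le\eps_0$, $M\geq1/\eps$ and $E\geq0$. Let $(v,R)$ be a smooth solution of \eqref{ER} on $[0,1]\times\T^2$, with $v$ divergence-free and of zero mean and $R$ symmetric, such that at all times
\[
\|R\|_{C^0}\le\eps,\qquad\Big|\frac12\|v\|_{L^2}^2-E\Big|\le\eps,\qquad\|v\|_{C^2}+\|R\|_{C^2}\le M .
\]
Then there is a smooth solution $u$ of \eqref{E} with $\sup_{t\le1}\|u(t)-v(t)\|^2_{L^2}\le C_*\,\eps\log M$.
\end{theorem}

To prove it, we replace $v$ by many weak vortices and add one very small, very fast dipole. When the dipole meets a weak vortex it can carry it along a circular arc and then leave in any direction. It can thus visit the vortices in a prescribed order, transporting momentum among them, and a suitable itinerary reproduces $\diver R$. A fixed point argument provides an initial datum for which this itinerary is followed.

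Fast dipoles were used as carriers of Reynolds stress by Bru\`e, Colombo and Kumar \cite{BCK}, within convex integration; see \cite{Ch} for their use in a proof of nonuniqueness. Steering an ideal flow by small forces was proposed by Shnirelman \cite{Sh}, and Dorsz and Glass \cite{DG} control point vortices by a single externally driven one. Our dipole moves freely. Encoding an itinerary in a chain of near collisions is a classical idea in celestial mechanics, see \cite{BM}.

\section{Notation and preliminary tools}

We identify $\R^2$ with $\C$, so that $x^\perp=ix$. Gradients and scalar products on $\C^N$ are the real ones, $|F|_1=\sum_a|F_a|$, and $\mathbf e_a$ is the $a$-th coordinate vector. Let $G$ be the zero-mean solution of $\Delta G=\delta_0-1$ on $\T^2$, and set $G_0=\frac1{2\pi}\log|\cdot|$, $K=\nabla^\perp G$ and $K_0=\nabla^\perp G_0$. The kernel $K$ is odd, and $G-G_0$ is smooth away from $\Z^2\setminus\{0\}$.

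The letter $C$ denotes absolute constants, also when it is an exponent. The letter $A$ denotes one large absolute integer, on which the constants $C$ do not depend.

Fix a smooth, radial, nonincreasing probability density $\rho_*$ supported in the unit disc. Given points $Y_\alpha(0)\in\C$, circulations $\Gamma_\alpha$ and a small $r>0$, set
\[
h=r^A,\qquad\rho_\alpha(0,x)=h^{-10}\rho_*\big(h^{-5}(x-Y_\alpha(0))\big).
\]
The \emph{vortex flow with parameter $r$} is the global smooth solution of \eqref{E} with datum $\sum_\alpha\Gamma_\alpha K*\rho_\alpha(0)$. Let $\rho_\alpha(t)$ be transported on $\R^2$ by this solution $u$. Since constants are preserved by transport, $u(t)=\sum_\alpha\Gamma_\alpha K*\rho_\alpha(t)$. The centers $Y_\alpha(t)=\int x\rho_\alpha(t,x)\,dx$ are $C^1$ in time and depend continuously on the initial points, locally uniformly in $t$.

The next result shows that polynomially small cores survive, however unstable the motion of the centers is. The use of energy and rearrangements for long time confinement follows Meyer \cite{Me}, and the estimate of the outer mass goes back to \cite{MP,ISG}.

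\begin{prop}\label{p:conf}
Let $r$ be small enough. Suppose that there are at most $1/r$ vortices, that $r\le|\Gamma_\alpha|\le1$, and that on $[0,t_*]$, with $t_*\le2$, the centers have mutual distances at least $r$ in $\T^2$. Then on $[0,t_*]$ each $\rho_\alpha$ is supported in $B_h(Y_\alpha)$, and
\begin{equation}\label{ode}
\dot Y_\alpha=\sum_{\beta\neq\alpha}\Gamma_\beta K(Y_\alpha-Y_\beta)+O(r^{10}).
\end{equation}
\end{prop}

\begin{proof}
Equation \eqref{ode} follows from the bound on the supports and the oddness of $K$. By continuity, it suffices to assume that all supports lie in $B_h(Y_\alpha)$ and that $I_\alpha=\int|x-Y_\alpha|^2\rho_\alpha\le10h^{10}$, and to improve both bounds.

Fix $\alpha$ and drop the index. In $B_{r/2}(Y)$ we have $u=\Gamma K_0*\rho+\nabla^\perp\psi$ with
\[
\|\psi\|_{C^3}+\|\partial_t\psi\|_{C^2}+|\dot Y|+|\Gamma|^{-1}\le B:=r^{-C}.
\]
For the time derivative we used that, by symmetrization, the self-interaction contributes at most $C\|\nabla^2\phi\|_{C^0}$ to $\frac d{dt}\int\phi\rho_\beta$. Pass to the variable $y=x-Y$, and let $\tilde\psi$ be $\psi$ minus its first order Taylor polynomial at $y=0$. Then $\rho$ has zero first moment and is transported by $\Gamma K_0*\rho+\nabla^\perp\tilde\psi+b(t)$, where $|b|\le CBh^{10}$. Moreover $|\tilde\psi|\le CB|y|^2$ and $|\partial_t\tilde\psi|\le CB^2|y|^2$. Hence
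\[
\frac d{dt}\Big(\frac\Gamma2\int\rho\,G_0*\rho+\int\rho\tilde\psi\Big)=\int\rho\,(\partial_t\tilde\psi+b\cdot\nabla\tilde\psi)=O(B^2h^{10}),
\]
so $\iint\log|y-y'|\rho(y)\rho(y')$ exceeds its initial value by at most $CB^3h^{10}$. By the Riesz rearrangement inequality, $\iint\log_+(2h^5/|y-y'|)\rho(y)\rho(y')$ does not exceed its initial value. Adding the two bounds gives
\[
\iint\log_+\frac{|y-y'|}{2h^5}\,\rho(y)\rho(y')\le CB^3h^{10}.
\]
Splitting at $|y-y'|=4h^5$, we get $2I=\iint|y-y'|^2\rho(y)\rho(y')\le16h^{10}+CB^3h^{12}$. Thus $I\le9h^{10}$.

For the support, let $\Phi=\log(|y|/h)+2\pi\tilde\psi/\Gamma-t/2$. The transporting field equals $\frac\Gamma{2\pi}\nabla^\perp\Phi+\Gamma(K_0*\rho-K_0)+b$. On $\{e^{-20}h\le|y|\le h\}$ we have $|\nabla^j\Phi|\le Ch^{-j}$ for $j=1,2$, and the material derivative satisfies
\begin{equation}\label{DPhi}
D_t\Phi\le-\tfrac14+\Gamma(K_0*\rho-K_0)\cdot\nabla\Phi .
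\end{equation}
Let $\phi=\chi(\Phi)$, where $\chi$ is smooth and nondecreasing, equal to $0$ below $-12$ and to $1$ above $-11$. Then $\phi=0$ for $|y|\le e^{-13}h$, and $\phi=1$ for $e^{-9}h\le|y|\le h$. Split $\rho=\rho^{\rm in}+\rho^{\rm out}$ at the radius $e^{-14}h$, so that $\int\rho^{\rm out}\le CIh^{-2}$. Taylor's formula and the vanishing first moment give $|K_0*\rho^{\rm in}-K_0|\le CIh^{-3}$ on the support of $\nabla\phi$. Using \eqref{DPhi} and symmetrizing the term quadratic in $\rho^{\rm out}$, we find
\[
\frac d{dt}\int\phi\rho\le CI^2h^{-6}\le Ch^{14}.
\]
The part of $\rho$ outside the radius $e^{-9}h$ therefore has mass at most $Ch^{14}$. Since $\rho\le Ch^{-10}$, it generates a velocity at most $Ch^2$. Splitting $\rho$ at this new radius gives $|K_0*\rho-K_0|\le Ch^2$ for $e^{-8}h\le|y|\le h$. There $D_t\Phi<0$, so no particle of the support reaches the radius $e^{-6}h$.
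\end{proof}

We next describe the forces that the dipole will exert. Let $X\in\C^N$, with $N\geq2$. For $e=(a,b,k)$ with $k\in\Z^2$, identified with $(b,a,-k)$, set $\ell_e(X)=|X_b+k-X_a|$. We call $e$ an \emph{edge} of $X$ if $0<\ell_e(X)\le3$. A \emph{load} at $X$ is a function $L=\sum_ew_e\ell_e$ on $\C^N$, where the sum runs over the edges of $X$ and $w_e\geq0$. Its \emph{force} is $\nabla L(X)$ and its \emph{cost} is $L(X)$. The components of a force always have zero sum.

Given a large $\Lambda$, an edge is \emph{free} if its segment has distance at least $\eta=\Lambda^{-6}$ from all points of $\{X_1,\dots,X_N\}+\Z^2$ except its endpoints. A load is free if it charges only free edges. We denote by $\Pi$ the orthogonal projection of $\C^N$ onto $\{\sum_a\xi_a=0\}$.

\begin{lemma}\label{l:loads}
Suppose that $N\le\Lambda$ and that the points $X_a$ have mutual distances at least $\Lambda^{-1}$ in $\T^2$.
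\begin{itemize}
\item[$(i)$] Every $F\in\C^N$ with zero sum is the force of a load of cost at most $C|F|_1$.
\item[$(ii)$] For every load there is a free load with the same force and at most twice the cost.
\item[$(iii)$] The free edges connect all the vertices. There is a free load $L$ with zero force, cost $1$ and $\nabla^2L(X)\geq\Lambda^{-C}\Pi$.
\end{itemize}
All these loads can be chosen as Borel functions of the data.
\end{lemma}

\begin{proof}
For $a\neq1$, consider the four edges $(1,a,k)$ for which both coordinates of $X_a+k-X_1$ lie in $[-2,-1)\cup[1,2)$. The vector $F_a$ is a nonnegative combination of their directions, with coefficients at most $C|F_a|$. Summing over $a\neq1$ proves $(i)$.

If an edge is not free, break it into two at an obstructing point. Each piece is shorter by at least $1/(2\Lambda)$, and its direction changes by at most $C\eta\Lambda$. After at most $6\Lambda$ generations we obtain a chain of free edges whose directions are within $C\eta\Lambda^2$ of the original one. Its length is at most $\frac{11}{10}\ell_e$, so it has at most $4\Lambda$ pieces. In particular the free edges connect all the vertices.

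Replacing each edge of a load $L$ by its chain changes the force by at most $C\eta\Lambda^4L(X)$ in the norm $|\cdot|_1$. By $(i)$, this error is corrected by a load of cost at most $L(X)/10$. Iterating gives $(ii)$.

For $(iii)$, put weight $1$ on every free edge and cancel the resulting force by $(i)$ and $(ii)$. The total cost is at most $\Lambda^C$. If $n_e$ is a unit normal to $e=(a,b,k)$, then
\[
\nabla^2\ell_e[\xi,\xi]=|(\xi_b-\xi_a)\cdot n_e|^2/\ell_e .
\]
Summing along the chains of two transversal edges from $(i)$, we get
\[
\max_a|\xi_a-\xi_1|\le C\Lambda\max_{e\text{ free}}\big(\nabla^2\ell_e[\xi,\xi]\big)^{1/2}+C\eta\Lambda^3\max_a|\xi_a-\xi_1| .
\]
We absorb the last term and normalize the cost.
\end{proof}

\section{Steering point vortices with a free dipole}

This section is the core of the paper. Consider $N$ vortices with the same circulation $g>0$. Their free motion is $ig\dot X=\nabla H(X)$, where
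\[
H(X)=-\frac{g^2}2\sum_{a\neq b}G(X_a-X_b).
\]
We show that a motion driven by a load of small cost is followed by an exact Euler flow.

\begin{theorem}\label{t:steer}
There is an absolute $\mu_0>0$ such that the following holds for all large integers $\Lambda$. Let $2\le N\le\Lambda$, $\Gamma\le1$, $\Lambda^{-1}\le g\le\mu_0\Gamma$ and $\Theta=\Gamma^2/2\pi$. Let $X^*\in C^1([0,1];\C^N)$ satisfy $|\dot X^*|\le\Lambda$ and, for every $s\in[0,1]$:
\begin{itemize}
\item[$(a)$] the points $X_a^*(s)$ have mutual distances at least $\Lambda^{-1}$ in $\T^2$, and one of the two coordinate circles through $X_1^*(s)$ has distance at least $\Lambda^{-1}$ from all the other points;
\item[$(b)$] $|H(X^*(s))-H(X^*(0))|\le\Theta$;
\item[$(c)$] $\nabla H(X^*(s))-ig\dot X^*(s)$ is the force of a load of cost at most $\Theta/4$, which is Borel in $s$.
\end{itemize}
Then there is a smooth zero-mean solution $u$ of \eqref{E} such that
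\begin{equation}\label{st:en}
\Big|\frac12\|u\|_{L^2}^2-H(X^*(0))\Big|\le CA^3(\Gamma^2+Ng^2)\log\Lambda
\end{equation}
and, for $0\le t\le1-\Lambda^{-1}$ and every zero-mean $\phi\in C^1(\T^2)$,
\begin{equation}\label{st:weak}
\Big|\int\phi\curl u(t)-g\sum_a\phi(X_a^*(t))\Big|\le\Lambda^{-1}\|\nabla\phi\|_{C^0}.
\end{equation}
\end{theorem}

We first choose the load. Given loads $L_s$ at $X^*(s)$, set
\begin{equation}\label{avg}
\mathcal E(X)=\exp\frac{H(X^*(0))-H(X)}\Theta,\qquad\mathcal K(X,s)=\frac{\mathcal E(X)}{\mathcal E(X^*(s))}L_s(X),\qquad\mathcal F=\frac ig\nabla_X\mathcal K .
\end{equation}
The averaged motion of the vortices will turn out to be $X'=\mathcal F(X,s)$. If $L_s$ has the force in $(c)$ and cost exactly $\Theta$, then $X^*$ solves this equation. The initial value problem for its linearization may be exponentially unstable. The next lemma shows that a boundary value problem can nevertheless be solved with a polynomial loss. Its proof is an eigenvalue counting argument in the manner of Wegner \cite{We}.

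\begin{lemma}\label{l:bvp}
There is a Borel family of free loads $L_s$, with the force in $(c)$ and cost $\Theta$, with the following property. If $\mathcal M(s)=D_X\mathcal F(X^*(s),s)$, then for every $f\in L^\infty(0,1;\C^N)$ the problem
\begin{equation}\label{bvp}
\zeta'=\mathcal M\zeta+f,\qquad\zeta(1)=-\zeta(0)
\end{equation}
has a unique solution, and $\|\zeta\|_{L^\infty}\le\Lambda^C\|f\|_{L^\infty}$.
\end{lemma}

\begin{proof}
By Lemma \ref{l:loads} there is a free load $L^1_s$ with the force in $(c)$ and cost at most $\Theta/2$. Let $L^2_s$ be the load of Lemma \ref{l:loads}$(iii)$. By $(a)$, there is a free edge of length $1$ from the vertex $1$ to itself, and its length function $\ell_\circ$ is constant. For $\beta\in[0,1]$, the free load
\[
L_s=L^1_s+\tfrac12\beta\Theta L^2_s+\big(\Theta-L^1_s(X^*(s))-\tfrac12\beta\Theta\big)\ell_\circ
\]
has the required force and cost. Since $L^2_s-\ell_\circ$ vanishes at $X^*(s)$ together with its gradient,
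\[
\nabla^2_X\mathcal K(X^*(s),s)=S(s)+\beta B(s),\qquad B=\tfrac12\Theta\nabla^2L^2_s\geq\Lambda^{-C}\Pi,
\]
with $S$ independent of $\beta$. The symmetric matrices $S$ and $B$ are bounded by $\Lambda^C$. By translation invariance, they vanish on the kernel of $\Pi$.

Problem \eqref{bvp} reads $\mathcal A_\beta\zeta=igf$, where $\mathcal A_\beta=ig\partial_s+S+\beta B$ has antiperiodic boundary conditions. This operator is self-adjoint on $L^2$, with compact resolvent. Its eigenvalues and normalized eigenfunctions can be arranged in branches $\alpha_j(\beta),\zeta_j(\beta)$ that are analytic in $\beta$ \cite[Theorem VII.3.9]{Ka}, and $\alpha_j'=\langle B\zeta_j,\zeta_j\rangle\in[0,\Lambda^C]$. The eigenvalues of $ig\partial_s$ are the odd multiples of $\pi g$, each with multiplicity $2N$. Hence at most $\Lambda^C$ branches meet $[-1,1]$.

The Poincar\'e inequality for antiperiodic functions gives
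\[
\pi g\le g\|\partial_s\zeta_j\|_{L^2}\le|\alpha_j|+\Lambda^C\|\Pi\zeta_j\|_{L^2}.
\]
Thus $\alpha_j'\geq\Lambda^{-C}$ whenever $|\alpha_j|\le g$. For $0<\tau\le g$, the set of $\beta$ for which the spectrum meets $[-\tau,\tau]$ therefore has measure at most $\Lambda^C\tau$. So some $\beta\in[0,1]$ satisfies $\|\mathcal A_\beta^{-1}\|_{L^2\to L^2}\le\Lambda^C$. The equation then bounds $\zeta$ in $H^1\subset L^\infty$.
\end{proof}

We fix these loads $L_s=\sum_ew_e(s)\ell_e$ and set
\[
\mu=g/\Gamma,\qquad\delta=\Lambda^{-A},\qquad d=\delta^A,\qquad s_j=j\delta .
\]
We write $\hO(x)$ for $O(\delta^{-C}x)$. Note that $\Lambda^C\sqrt\delta$ is small and that $\hO(d)$ is smaller than $\delta^{10}$.

\medskip
\noindent\emph{The itinerary.} For $0\le j<1/\delta$, consider the edges that are free for $X^*(s)$ at some $s\in[s_j,s_{j+1}]$. Give each of them a positive even multiplicity
\begin{equation}\label{count}
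n_e=\int_{s_j}^{s_{j+1}}\frac{w_e(s)}{\Gamma d\,\mathcal E(X^*(s))}\,ds+O(1).
\end{equation}
The resulting multigraph is connected and has even degrees, so it has an Eulerian circuit based at the vertex $1$. We call this circuit \emph{block $j$}. It has at most $\Lambda^C\delta/d$ steps.

Concatenating the blocks gives edges $e_1,\dots,e_n$. We lift this walk to the plane, where it visits points $P_0,\dots,P_n$ of the form $P_k=X_{a_k}+m_k$ with fixed $m_k\in\Z^2$. Put $P_{n+1}=P_{n-1}$. If $e_k$ belongs to block $j$, let $\bar\vartheta_k$ be an argument of $P_k-P_{k-1}$ at $X=X^*(s_j)$, using the last block for $k=n+1$. We choose these arguments so that $1\le\bar\vartheta_{k+1}-\bar\vartheta_k<1+2\pi$.

\medskip
\noindent\emph{The initial data.} We use the vortex flow with parameter $r=d^2$, made of $N$ vortices $X_a$ with circulation $g$ and two vortices $Y_\pm$ with circulations $\pm\Gamma$. Write
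\[
Y_\pm=Z\pm\tfrac i2De^{i\vartheta},
\]
with $D>0$ and $\vartheta$ continuous in time. An isolated dipole would have velocity $\frac\Gamma{2\pi D}e^{i\vartheta}$. The data depend on a parameter $(\sigma_0,\xi_0)$ in $\mathcal Q=[-\delta,\delta]\times\{|\xi_0|\le\sqrt\delta\}$. At time $0$ we take
\[
X=X^*(0)+\xi_0,\qquad D=d\,\mathcal E(X),\qquad Z=P_0+\delta\frac{P_1-P_0}{|P_1-P_0|},\qquad\vartheta=\arg(P_1-Z)+\sigma_0 .
\]
Here and below, $\arg(P_k-Z)$ is the determination closest to $\bar\vartheta_k$.

\medskip
\noindent\emph{The flights.} Set $t_0=0$. Flight $k$ begins at time $t_{k-1}$, with \emph{aiming error} $\sigma_{k-1}=\vartheta-\arg(P_k-Z)$. We follow its target in the frame of the dipole,
\[
z=(P_k-Z)e^{-i\vartheta}.
\]
The flight ends at the first time $t_k$ at which $\re z=-\delta$ (an \emph{exit}) or $\vartheta=\bar\vartheta_{k+1}+1$ (an \emph{overturn}). If $e_k$ belongs to block $j$, we say that the flight is \emph{well prepared} when $t_{k-1}\le3/2$, all centers have kept mutual distances at least $d^2$ up to $t_{k-1}$, and at that time
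\begin{equation}\label{prep}
\begin{gathered}
|X-X^*(s_j)|\le3\sqrt\delta,\qquad d/3\le D\le3d,\qquad|\sigma_{k-1}|\le\delta,\\
|P_{k-1}-Z|\le5\delta,\qquad\re\big((P_{k-1}-Z)e^{-i\vartheta}\big)\le-\delta/2 .
\end{gathered}
\end{equation}

\begin{lemma}\label{l:flight}
A well prepared flight has the following properties.
\begin{itemize}
\item[$(i)$] It lasts at most $100d/\Gamma$. Meanwhile $X$ moves by at most $\Lambda^Cd$, we have $d/3\le D\le3d$, all mutual distances are at least $d/C$, and $\vartheta(t')\geq\vartheta(t)-\frac1{10}$ for $t\le t'$.
\item[$(ii)$] If it ends with an exit, then $|z|\le5\delta$ and $\re\dot z<0$ at time $t_k$. With $X$ evaluated at $t_{k-1}$ on the right-hand sides,
\begin{align}
t_k-t_{k-1}&=\Theta^{-1}\Gamma d\,\mathcal E(X)\ell_{e_k}(X)+O(\Lambda^C\delta d),\label{dt}\\
ig\big(X(t_k)-X(t_{k-1})\big)&=(t_k-t_{k-1})\nabla H(X)+\Gamma d\,\mathcal E(X)\big(e^{i\vartheta(t_k)}-e^{i\vartheta(t_{k-1})}\big)\mathbf e_{a_k}+O(\delta d).\label{dX}
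\end{align}
\item[$(iii)$] If $\sigma_{k-1}=\mp\delta$, it ends with an exit, $\pm\im z>D$ throughout, and $\vartheta$ varies by $\hO(d)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $r_\pm=|P_k-Y_\pm|$. We argue by continuity, assuming that during the flight
\begin{equation}\label{boot}
t-t_{k-1}\le\frac{100d}\Gamma,\quad|X-X^*(s_j)|\le4\sqrt\delta,\quad\frac d4\le D\le4d,\quad\Big|\log\frac{r_+}{r_-}\Big|\le5,\quad|z|\le4,
\end{equation}
and that $Z$ has distance at least $\delta/4$ from all points of $\{X_a\}+\Z^2$ other than $P_k$. Since $r_++r_-\geq D$, all mutual distances are then at least $d/C$, and \eqref{ode} applies.

\smallskip
\noindent\emph{Momentum and energy.} By the oddness of $K$, the interaction between the dipole and its target cancels in the derivative of $gX_{a_k}+\Gamma(Y_+-Y_-)$. Therefore
\begin{equation}\label{mom}
\frac d{dt}\big(igX-\Gamma De^{i\vartheta}\mathbf e_{a_k}\big)=\nabla H(X)+\hO(d),
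\end{equation}
and $X$ moves by at most $\Lambda^Cd$. By \eqref{ode}, the Hamiltonian $-\frac12\sum_{\alpha\ne\beta}\Gamma_\alpha\Gamma_\beta G(Y_\alpha-Y_\beta)$ of all $N+2$ centers has changed by $O(d^2)$ since time $0$. Up to a fixed constant and an error $\hO(d)$, it equals $H(X)+\Theta\log D-\Theta\mu\log(r_+/r_-)$. Our choice of $D(0)$ thus gives
\begin{equation}\label{size}
D=D_0\,(r_+/r_-)^\mu\big(1+\hO(d)\big),\qquad D_0:=d\,\mathcal E(X(t_{k-1})).
\end{equation}
By $(b)$, and since $\mu$ is small, $d/3\le D\le3d$.

\smallskip
\noindent\emph{The cores do not meet.} If $|z|\geq D$, then $|\log(r_+/r_-)|\le\log3$. Consider a time interval on which $|z|\le D$, with equality at its beginning. The quantity $J=D^2-\mu(r_+^2-r_-^2)$ is proportional to the classical invariant $\sum\Gamma_\alpha\Gamma_\beta|Y_\alpha-Y_\beta|^2$ of three planar vortices. The remaining terms in the velocities of $P_k$ and $Y_\pm$ are values of a single $\Lambda^C$-Lipschitz field, up to the error in \eqref{ode}. Hence $J$ varies by $\hO(d^3)$. Since $|J-D^2|\le2\mu D^2$, the function $\log D$ varies by at most $\frac52\mu$. Now \eqref{size} gives $|\log(r_+/r_-)|\le\log3+3<5$.

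\smallskip
\noindent\emph{The passage.} Let $c=\Gamma/(2\pi D_0)$. For $|z|\geq10d$, equations \eqref{ode} and \eqref{size} give
\begin{equation}\label{far}
|\dot\vartheta|\le C\frac{\mu cd}{|z|^2}+\hO(1),\qquad|\dot z+c|\le C\frac{cd}{|z|}+\hO(1).
\end{equation}
Fix an absolute $C_0\geq10$ such that $|\dot z+c|\le c/10$ for $|z|\geq C_0d$. The strip $|\re z|\le C_0d$ can then be entered only from the right and left only to the left. By \eqref{far}, outside the strip the total variation of $\vartheta$ is $O(\mu)$, and that of $z+ct$ is $\hO(d)$. The same holds in the strip if $z$ avoids the disc $|z|\le C_0d$.

Otherwise $|z|\le3C_0d$ for the whole time spent in the strip, because the motion outside the disc is almost horizontal. In that case consider
\[
Q=Y_+-Y_-+\mu(P_k-Z)=e^{i\vartheta}(iD+\mu z).
\]
By \eqref{mom} and \eqref{ode}, $\dot Q=-\mu\dot Z+\hO(1)=-\mu ce^{i\vartheta}(1+O(\mu))$. Consequently
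\[
\frac d{dt}\arg Q=\frac{\mu c}{D_0}(1+O(\mu)),\qquad\arg Q=\vartheta+\frac\pi2+O(\mu).
\]
So the dipole turns counterclockwise for as long as it carries its target. Since the flight ends at an overturn, the time spent in the strip is at most $Cd/(\mu c)$.

In both cases $\vartheta$ is nondecreasing up to an error $O(\mu)$, and
\begin{equation}\label{line}
z(t)=z(t_{k-1})-c(t-t_{k-1})+\hO(d),\qquad z(t_{k-1})=\big(\ell_{e_k}(X)+O(\delta)\big)e^{-i\sigma_{k-1}},
\end{equation}
where the last $O(\delta)$ is real. This improves the first and last bounds in \eqref{boot}, and gives $|\im z|\le4\delta$. While $\re z\geq\delta$, the angle $\vartheta$ varies by $\hO(d)$. During that time $Z$ follows a straight line up to $\hO(d)$, moving away from $P_{k-1}$ and staying within $C\delta$ of the segment $[P_{k-1},P_k]$. All other points of $\{X_a\}+\Z^2$ have distance at least $\eta/2$ from this segment. Afterwards $|z|\le5\delta$. This closes the continuity argument and proves $(i)$.

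Formula \eqref{dt} follows from \eqref{line} and $1/c=\Gamma D_0/\Theta$. Formula \eqref{dX} follows from \eqref{mom} and \eqref{size}, since $r_+/r_-=1+\hO(d)$ at both ends. If $\sigma_{k-1}=\mp\delta$, then \eqref{line} gives $\pm\im z\geq\delta/(3\Lambda)$ throughout, and $(iii)$ follows from \eqref{far}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:steer}]
During a well prepared flight, $z-iD/2$ never vanishes. Follow its argument continuously, starting in $(-1,1)$. At an exit this argument lies in $(\frac\pi2,\frac{3\pi}2)+2\pi\Z$. We speak of a \emph{left exit} if it lies in $(\frac\pi2,\frac{3\pi}2)$. We call flight $k$
\begin{itemize}
\item \emph{short} if it ends with a left exit and $\sigma_k<-\delta$;
\item \emph{good} if it ends with a left exit and $|\sigma_k|\le\delta$;
\item \emph{long} in all other cases.
\end{itemize}
By Lemma \ref{l:flight}$(iii)$ and $\bar\vartheta_{k+1}\geq\bar\vartheta_k+1$,
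\begin{equation}\label{bdry}
\text{flight $k$ is short if $\sigma_{k-1}=-\delta$, and long if $\sigma_{k-1}=\delta$.}
\end{equation}
Let $\tau_0=0$, let $\tau_{j+1}$ be the time at which block $j$ is completed, and put $\xi(s_j)=X(\tau_j)-X^*(s_j)$. The \emph{run} associated with a parameter consists of the successive flights. It stops when a flight is not good, when a completed block gives $|\xi(s_j)|\geq2\sqrt\delta$, or when the itinerary is exhausted.

\smallskip
\noindent\emph{Step 1: averaging.} Consider a completed block $j$ of a run. By Lemma \ref{l:flight}$(i)$, $X$ moves by at most $\Lambda^C\delta$ during the block. We may thus replace $X$ by $X(\tau_j)$ on the right-hand sides of \eqref{dt} and \eqref{dX}, with an error $\Lambda^C\delta d$ per flight. Summation by parts and \eqref{prep} give
\begin{align*}
\sum_k\big(e^{i\vartheta(t_k)}-e^{i\vartheta(t_{k-1})}\big)\mathbf e_{a_k}&=-\sum_ke^{i\vartheta(t_{k-1})}(\mathbf e_{a_k}-\mathbf e_{a_{k-1}})+O(1)\\
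&=-\sum_en_e\big(\nabla\ell_e(X(\tau_j))+O(\Lambda^C\delta)\big)+O(1).
\end{align*}
Using \eqref{count} and \eqref{avg}, we obtain
\begin{equation}\label{block}
\begin{aligned}
\tau_{j+1}-\tau_j&=\Theta^{-1}\int_{s_j}^{s_{j+1}}\mathcal K(X(\tau_j),s)\,ds+O(\Lambda^C\delta^2),\\
X(\tau_{j+1})-X(\tau_j)&=\int_{s_j}^{s_{j+1}}\mathcal F(X(\tau_j),s)\,ds+O(\Lambda^C\delta^2).
\end{aligned}
\end{equation}
Since $\mathcal K(X^*(s),s)=\Theta$, we have $\tau_j=s_j+O(\Lambda^C\sqrt\delta)$. Together with Lemma \ref{l:flight}, these bounds show by induction that every flight of a run is well prepared.

Interpolate $\xi$ linearly on the completed blocks. Subtract the equation of $X^*$ from \eqref{block} and expand $\mathcal F$ around $X^*$. As $|\xi|\le3\sqrt\delta$, we get
\begin{equation}\label{volt}
\xi(s)=\xi_0+\int_0^s\mathcal M\xi+\mathcal N(s),\qquad|\mathcal N|\le\Lambda^C\delta,\qquad\mathcal N(0)=0 .
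\end{equation}

\smallskip
\noindent\emph{Step 2: the two kinds of failure are open.} Let $\mathcal Q_-$ and $\mathcal Q_+$ be the sets of parameters whose run stops at a short flight and at a long flight, respectively. They are disjoint. By \eqref{bdry}, they contain the faces $\{\sigma_0=-\delta\}$ and $\{\sigma_0=\delta\}$, respectively. We claim that they are open in $\mathcal Q$.

Exits are transversal. Hence, among the parameters whose run reaches flight $k$ and exits from it, $t_k$ and $\sigma_k$ are continuous and being a left exit is locally constant. By the almost monotonicity of $\vartheta$, a short or good flight stays away from an overturn. For the same reason, a flight close to an overturning one either overturns or exits with $\sigma_k>1/2$. So being short and being long are both open conditions among the parameters that reach flight $k$.

Suppose now that a run stops at a short flight $k$. By \eqref{bdry}, we have $|\sigma_l|<\delta$ for $l<k-1$, and $\sigma_{k-1}<\delta$. The conditions $|\xi(s_j)|<2\sqrt\delta$ met along the way are open. A nearby run therefore stops at a short flight, either $k-1$ or $k$. The argument for $\mathcal Q_+$ is symmetric, and the claim follows.

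Consequently the continuous function
\[
\Xi=\dist(\cdot,\mathcal Q\setminus\mathcal Q_-)-\dist(\cdot,\mathcal Q\setminus\mathcal Q_+)
\]
is positive on $\{\sigma_0=-\delta\}$ and negative on $\{\sigma_0=\delta\}$. Its zero set $\mathcal Q_0$ consists exactly of the parameters whose run has only good flights.

\smallskip
\noindent\emph{Step 3: the fixed point.} Let $\chi:[0,\infty)\to[0,1]$ be continuous, equal to $1$ on $[0,1]$ and to $0$ on $[\frac32,\infty)$. For a parameter in $\mathcal Q_0$ define
\[
\widetilde{\mathcal N}(s)=\chi\Big(\delta^{-1/2}\max_{[0,s]}|\xi|\Big)\mathcal N(s),
\]
extended by zero after the run stops. A run in $\mathcal Q_0$ can stop early only after the cutoff has vanished. Thus $\widetilde{\mathcal N}\in C([0,1];\C^N)$ depends continuously on the parameter in $\mathcal Q_0$. Let $\zeta$ solve \eqref{bvp} with $f=\mathcal M\widetilde{\mathcal N}$, so that $|\zeta|\le\Lambda^C\delta$. By Tietze's theorem, $\zeta(0)$ extends to a continuous map $\Psi:\mathcal Q\to\{|\xi_0|\le\sqrt\delta\}$.

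Let ${\rm pr}$ be the nearest point projection onto $[-\delta,\delta]$. By Brouwer's theorem, the map $(\sigma_0,\xi_0)\mapsto({\rm pr}(\sigma_0+\Xi),\Psi)$ has a fixed point in $\mathcal Q$. The signs of $\Xi$ on the two faces force $\Xi=0$ there. So the fixed point lies in $\mathcal Q_0$ and satisfies $\xi_0=\zeta(0)$.

As long as $|\xi|\le\sqrt\delta$, both $\xi$ and $\zeta+\widetilde{\mathcal N}$ solve the linear integral equation \eqref{volt}. They therefore coincide, and $|\xi|\le\Lambda^C\delta\le\sqrt\delta/2$. By continuity this bound holds on $[0,1]$, and the whole itinerary is performed.

\smallskip
\noindent\emph{Step 4: conclusion.} For this parameter, $|X(t)-X^*(t)|\le\Lambda^C\sqrt\delta$ and $D\le3d$ for $t\le1-\Lambda^{-1}$. With Proposition \ref{p:conf}, this gives \eqref{st:weak}. The energy is constant and equals
\[
-\frac12\sum_{\alpha,\beta}\Gamma_\alpha\Gamma_\beta\iint G(x-y)\rho_\alpha(0,x)\rho_\beta(0,y)\,dx\,dy .
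\]
The terms with two distinct weak vortices give $H(X^*(0))+O(\Lambda^C\sqrt\delta)$. Those coupling the weak vortices to the dipole give $\hO(d)$. The remaining ones are $O((\Gamma^2+Ng^2)|\log h|)$, where $h=\Lambda^{-2A^3}$. This proves \eqref{st:en}.
\end{proof}

\section{Approximation of rough Euler flows}

We first derive the shadowing theorem, by sampling the vorticity of the approximate solution.

\begin{proof}[Proof of Theorem \ref{t:shadow}]
Changing the pressure, we may take $R$ traceless. Put
\[
f=-\diver R,\qquad\Omega=4M,\qquad\rho=1+\frac{\curl v}\Omega\in\big[\tfrac12,\tfrac32\big],\qquad V=v+\frac{f^\perp}{\Omega\rho}.
\]
Then $v=\Omega K*\rho$ and $\|V\|_{C^1}\le CM$. The curl of \eqref{ER} reads $\partial_t\rho+\diver(\rho V)=0$. We choose
\[
N=\lceil M^A\rceil,\qquad g=\Omega/N,\qquad\Lambda=N^3,\qquad\Theta=40\eps,\qquad l=N^{-1/100}.
\]
In this proof a quantity is \emph{negligible} if it is $O(M^Cl^{1/2})$ uniformly in time. For $A$ large, such a quantity is much smaller than $\eps$.

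\smallskip
\noindent\emph{Sampling.} Let $X_1(0),\dots,X_N(0)$ be independent with density $\rho(0)$, and let $\dot X_a=V(t,X_a)$. At each time these points are independent with density $\rho(t)$. Let $\rho_N=\frac1N\sum_a\delta_{X_a}$. We claim that, with positive probability, condition $(a)$ of Theorem \ref{t:steer} holds and
\begin{equation}\label{sample}
\sup_{\|\nabla\phi\|_{C^0}\le1}\int\phi\,d(\rho_N-\rho)\le N^{-1/7},\qquad\Sigma:=\frac1{N^2}\sum_{a\neq b}\dist(X_a,X_b)^{-3/2}\le CM
\end{equation}
at all times.

By independence, $\rho_N-\rho$ and $V(\rho_N-\rho)$ have expected $H^{-2}$ norm at most $CMN^{-1/2}$ at each time. The continuity equation gives $\mathbb E\sup_t\|\rho_N-\rho\|_{H^{-3}}\le CMN^{-1/2}$. Mollifying $\phi$ at scale $N^{-1/6}$, we obtain the first bound with probability at least $9/10$. Next, $\mathbb E\Sigma\le C$ and $|\dot\Sigma|\le CM\Sigma$, so $\mathbb E\sup_t\Sigma\le CM$. This gives the second bound with probability at least $9/10$, and with it the separation required in $(a)$.

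Finally, suppose that at some time both coordinate circles through $X_1$ pass within $\Lambda^{-1}$ of other points. Then the same holds with $2\Lambda^{-1}$ for a time at least $(CM\Lambda)^{-1}$. At a fixed time the latter event has probability at most $CN^2\Lambda^{-2}$. So the former has probability at most $CM/N$. This proves the claim, and we fix such a sample.

Split $K$ and $G$ by a smooth cutoff at distance $l$ from the origin. The far parts are $Cl^{-2}$-Lipschitz, and the near parts are bounded by $Cl^{1/2}|x|^{-3/2}$. By \eqref{sample}, both
\[
H(X)-\frac12\|v\|_{L^2}^2\qquad\text{and}\qquad\sum_a\big|\nabla_aH(X)-igv(X_a)\big|
\]
are negligible. In particular $(b)$ holds. Moreover $F=\nabla H(X)-ig\dot X$ has components $f(X_a)/(N\rho(X_a))$, up to an error that is negligible in $|\cdot|_1$.

\smallskip
\noindent\emph{The load.} Let $\varphi\geq0$ be smooth, radial and supported in $\{\frac12\le|y|\le1\}$, with $\int|y|\varphi=2$. Writing $\hat y=y/|y|$, set
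\[
W(x,y)=l^{-3}\varphi(y/l)\big(4\eps+2\hat y\cdot R(x)\hat y\big)\geq0,\qquad\text{so that}\qquad\int W(x,y)\,\hat y\otimes y\,dy=4\eps\,{\rm Id}+R(x).
\]
Let $L$ be the load to which each ordered triple $(a,b,k)$ contributes the weight
\[
\frac{W(X_a,X_b+k-X_a)}{N^2\rho(X_a)\rho(X_b)}.
\]
The kernels involved are $M^Cl^{-4}$-Lipschitz. By \eqref{sample}, up to negligible errors, the cost of $L$ is $8\eps$ and $N\rho(X_a)\nabla_aL$ equals
\[
\int\big(W(X_a-y,y)-W(X_a,y)\big)\hat y\,dy=-\diver R(X_a)+O(Ml).
\]
Hence $|F-\nabla L|_1$ is negligible.

The components of $\nabla H$ and of $\nabla L$ have zero sum. It follows that the barycenter $\bar X$ of the lifted points has negligible velocity. Put $X_a^*=X_a-\bar X+\bar X(0)$. This translation preserves $(a)$ and $(b)$. Now $\nabla H-ig\dot X^*-\nabla L$ has zero sum and is still negligible in $|\cdot|_1$. By Lemma \ref{l:loads}$(i)$, condition $(c)$ holds with cost at most $9\eps$.

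\smallskip
\noindent\emph{Conclusion.} Let $u$ be given by Theorem \ref{t:steer}. Since $Ng^2\le\eps$, estimate \eqref{st:en} gives $\|u\|_{L^2}^2-\|v\|_{L^2}^2=O(A^4\eps\log M)$. Testing \eqref{st:weak} and \eqref{sample} with the stream function of $v$ shows that $\int(u-v)\cdot v$ is negligible for $t\le1-\Lambda^{-1}$. By \eqref{E} and \eqref{ER}, its time derivative is $O(M^C)$, so it is negligible on $[0,1]$. We conclude from
\[
\|u-v\|_{L^2}^2=\|u\|_{L^2}^2-\|v\|_{L^2}^2-2\int(u-v)\cdot v.\qedhere
\]
\end{proof}

To apply Theorem \ref{t:shadow} we need approximate solutions with $\eps\log M$ small. A single step of convex integration provides them. We use the planar waves of \cite{CDS}.

\begin{lemma}\label{l:nash}
Let $(\bar v,\bar R)$ be a smooth solution of \eqref{ER} on $[0,1]\times\T^2$, with $\bar v$ divergence-free and of zero mean, $\bar R\geq0$, and $\int(|\bar v|^2+\tr\bar R)=2E$ at all times. For every large integer $\kappa$ there is a smooth solution $(v,R)$ of \eqref{ER}, with $v$ divergence-free and of zero mean and $R$ symmetric, such that at all times
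\begin{gather*}
\|R\|_{C^0}+\Big|\frac12\|v\|_{L^2}^2-E\Big|+\|v-\bar v\|_{H^{-1}}=O(\kappa^{-1}),\qquad\|v\|_{C^2}+\|R\|_{C^2}=O(\kappa^C),\\
|v-\bar v|^2\le C\tr\bar R+O(\kappa^{-1}).
\end{gather*}
Here the constants in $O(\cdot)$ may depend on $(\bar v,\bar R)$.
\end{lemma}

\begin{proof}
Take a space-time partition $\sum_j\chi_j^2=1$ at scale $1/\kappa$, in which each support meets at most $C$ others. Freeze $\bar v$ and $\bar R$ at one point of each support, and diagonalize the frozen matrix. For $I=(j,m)$ with $m=1,2$, let $U_I$ be the frozen velocity, let $k_I^\perp$ be the $m$-th unit eigenvector, and let $a_I$ be $\chi_j$ times the square root of the corresponding eigenvalue. Rotate the vectors $k_I$ one after another by angles $O(1/\kappa)$, so that $|k_I\pm k_J|\geq1/\kappa$ whenever $I\neq J$ and the supports meet. Then
\[
\sum_Ia_I^2\,k_I^\perp\otimes k_I^\perp=\bar R+O(\kappa^{-1}).
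\]
With $\lambda=\kappa^6$, and using local coordinates on each support, define
\[
\Phi_I=\lambda k_I\cdot(x-tU_I),\qquad\psi_I=\sqrt2\,\lambda^{-1}a_I\sin\Phi_I,\qquad w=\sum_I\nabla^\perp\psi_I,\qquad v=\bar v+w .
\]
Let $\mathcal R$ be the usual operator of order $-1$, with values in symmetric matrices, such that $\diver\mathcal Rf=f-\int f$. It satisfies $\|\mathcal Rf\|_{C^0}\le C\|f\|_{C^0}$ and $\|\mathcal R\partial_mf\|_{C^0}\le C\|f\|_{C^{1/2}}$.

The linear error $\partial_tw+\diver(\bar v\otimes w+w\otimes\bar v)$ equals $\sum_I\nabla^\perp(\partial_t+U_I\cdot\nabla)\psi_I$ plus the divergence of a symmetric matrix of size $O(\kappa^{-1})$. The image of this sum under $\mathcal R$ is $O(\kappa\lambda^{-1/2})$.

The quadratic error is $\diver(w\otimes w-\bar R)$. Up to $O(\kappa^{-1})$, the matrix $w\otimes w-\bar R$ is a sum, with bounded overlap, of terms $bB\cos\Phi$. Here $b=a_Ia_J$, the matrix $B$ is the symmetric part of $k_I^\perp\otimes k_J^\perp$, and $\Phi=\Phi_I\pm\Phi_J$ satisfies $|\nabla\Phi|\geq\lambda/\kappa$. Since $|k_I|=|k_J|$, we have $B\nabla\Phi=\alpha\nabla\Phi$ for some $|\alpha|\le1$. Therefore
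\[
\diver(bB\cos\Phi)=\nabla(\alpha b\cos\Phi)+(B-\alpha\,{\rm Id})\nabla b\,\cos\Phi .
\]
The gradient goes into the pressure. Writing $\cos\Phi=|\nabla\Phi|^{-2}\nabla\Phi\cdot\nabla\sin\Phi$ and using the product rule, we see that the last terms contribute $O(\kappa^2\lambda^{-1/2}+\kappa^3\lambda^{-1})=O(\kappa^{-1})$ after applying $\mathcal R$.

This defines $R$ and bounds it. One integration by parts in the oscillating terms gives the estimate on the energy. The other bounds follow directly from the definitions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
We prove the three implications in turn.

\smallskip
\noindent\emph{Proof of $(i)\Rightarrow(ii)$.} After a Galilean transformation and a rescaling of time, we may assume that $u$ has zero mean and that $T=1$. The field $(1-\frac2n)u(\frac1n+(1-\frac2n)t)$ is a subsolution with energy at most $E$ on a neighborhood of $[0,1]$. Mollify it in space and time at scale $1/n^2$. By Jensen's inequality we obtain smooth solutions $(\bar v_n,R_n)$ of \eqref{ER} with
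\[
R_n\geq0,\qquad c_n(t):=E-\frac12\int(|\bar v_n|^2+\tr R_n)\geq0 .
\]
Moreover $\bar v_n\to u$ in $C_w$ and in $L^2_{t,x}$. Let $\varphi_n$ be a smooth probability density supported in a disc of radius $1/n$, and set $\bar R_n=R_n+c_n\varphi_n{\rm Id}$. This changes only the pressure, so Lemma \ref{l:nash} applies to $(\bar v_n,\bar R_n)$.

For fixed $n$ and large $\kappa$, the resulting pair satisfies the hypotheses of Theorem \ref{t:shadow} with $\eps=\kappa^{-1/2}$ and $M=\kappa^C$. Taking $\kappa$ large in terms of $n$, we find smooth solutions $u_n$ of \eqref{E} such that, at all times,
\[
\|u_n-\bar v_n\|_{H^{-1}}+\Big|\frac12\|u_n\|_{L^2}^2-E\Big|\le\frac1n,\qquad\|u_n-\bar v_n\|_{L^1}\le C\int\sqrt{\tr\bar R_n}+\frac1n .
\]
This proves $(ii)$. If $u$ is a weak solution, we start from $R=0$, and then $R_n\to0$ in $L^1_{t,x}$. Since $\int\sqrt{\varphi_n}\to0$, we get $u_n\to u$ in $L^1_{t,x}$, and by interpolation in $L^q_{t,x}$ for all $q<2$.

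\smallskip
\noindent\emph{Proof of $(ii)\Rightarrow(iii)$.} For fixed $n$, the solution of \eqref{NS} with datum $u_n(0)$ is smooth. By the energy estimate for the difference, it converges to $u_n$ in $C_tL^2_x$ as $\nu\to0$. It suffices to let $n=n(\nu)$ tend to infinity slowly enough. This also preserves the convergence in $L^q_{t,x}$.

\smallskip
\noindent\emph{Proof of $(iii)\Rightarrow(i)$.} Along a subsequence, $(u^\nu-u)\otimes(u^\nu-u)$ converges weakly to a positive semidefinite measure $R$. Then $u^\nu\otimes u^\nu\rightharpoonup u\otimes u+R$, and \eqref{ER} holds. The bound $\|u^\nu(t)\|_{L^2}\le\|u^\nu(0)\|_{L^2}$ shows that $R=R(t)\,dt$ and that the energy is at most $E$.
\end{proof}

\begin{remark}[The mode of convergence]
The restriction $q<2$ is necessary. By \cite{LMP}, a physically realizable planar flow conserves energy if its viscous approximations converge strongly in $L^2_{t,x}$. In our approximations the energy lost by the limit concentrates on sets of vanishing measure; it is not dissipated by viscosity. The initial data depend on $\nu$, and we claim no uniform H\"older bound. In three dimensions, our results concern only flows that are independent of one variable.
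\end{remark}

\begin{remark}[No selection]
The flat vortex sheet is the initial datum of infinitely many admissible weak solutions \cite{Sz}. By Corollary \ref{c:main}, each of them is physically realizable. Vanishing viscosity with strongly convergent data therefore does not select among them.
\end{remark}

\begin{proof}[Proof of Corollary \ref{c:main}]
The condition in $(i)$ is necessary by weak lower semicontinuity of the norm. If it holds, apply Theorem \ref{t:main} with $R=0$ and $E=\frac12\|u(0)\|_{L^2}^2$. The initial data converge weakly and their norms converge, so they converge strongly.

For $(ii)$, a limit of smooth solutions in $C_tL^2_x$ is a weak solution with constant energy. Conversely, such a solution belongs to $C_tL^2_x$, so its range is compact in $L^2$. The approximations of Theorem \ref{t:main}$(ii)$, with $E=\frac12\|u(0)\|^2_{L^2}$, thus satisfy $\int u_n\cdot u\to2E$ uniformly in time. Hence $\|u_n-u\|_{L^2}\to0$ uniformly in time.

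For $(iii)$, Giri and Radu \cite{GR} construct, for each $\theta<1/3$, a nonzero weak solution in $C^\theta(\R\times\T^2)$ with compact support in time. Start it at a time at which its energy is maximal, and apply $(i)$. On $\T^3$, regard this solution and its approximations as fields independent of $x_3$ with zero third component.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BM} S. V. Bolotin and R. S. MacKay, \emph{Periodic and chaotic trajectories of the second species for the $n$-centre problem}, Celestial Mech. Dynam. Astronom. \textbf{77} (2000).

\bibitem{BCK} E. Bru\`e, M. Colombo, and A. Kumar, \emph{Flexibility of two-dimensional Euler flows with integrable vorticity}, arXiv:2408.07934.

\bibitem{BD} E. Bru\`e and C. De Lellis, \emph{Anomalous dissipation for the forced 3D Navier--Stokes equations}, Comm. Math. Phys. \textbf{400} (2023).

\bibitem{BV} T. Buckmaster and V. Vicol, \emph{Nonuniqueness of weak solutions to the Navier--Stokes equation}, Ann. of Math. \textbf{189} (2019).

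\bibitem{CLLS} A. Cheskidov, M. C. Lopes Filho, H. J. Nussenzveig Lopes, and R. Shvydkoy, \emph{Energy conservation in two-dimensional incompressible ideal fluids}, Comm. Math. Phys. \textbf{348} (2016).

\bibitem{CDS} A. Choffrut, C. De Lellis, and L. Sz\'ekelyhidi Jr., \emph{Dissipative continuous Euler flows in two and three dimensions}, preprint (2012).

\bibitem{Ch} H. Choi, \emph{Nonuniqueness of solutions to 2D incompressible Euler equations with unbounded vorticity}, arXiv:2610.37653.

\bibitem{CD} M. Colombo and L. De Rosa, \emph{Regularity in time of H\"older solutions of Euler and hypodissipative Navier--Stokes equations}, SIAM J. Math. Anal. \textbf{52} (2020).

\bibitem{CDF} M. Colombo, L. De Rosa, and L. Forcella, \emph{Regularity results for rough solutions of the incompressible Euler equations via interpolation methods}, Nonlinearity \textbf{33} (2020).

\bibitem{CET} P. Constantin, W. E, and E. S. Titi, \emph{Onsager's conjecture on the energy conservation for solutions of Euler's equation}, Comm. Math. Phys. \textbf{165} (1994).

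\bibitem{DM} R. J. DiPerna and A. J. Majda, \emph{Oscillations and concentrations in weak solutions of the incompressible fluid equations}, Comm. Math. Phys. \textbf{108} (1987).

\bibitem{DG} J. Dorsz and O. Glass, \emph{Exact controllability of the vortex system by means of a single vortex}, preprint (2022).

\bibitem{Ga} L. Galeati, \emph{The 2D Euler equations are well-posed for generic initial data in $L^2$}, arXiv:2604.14100.

\bibitem{GR} V. Giri and R.-O. Radu, \emph{The Onsager conjecture in 2D: a Newton--Nash iteration}, Invent. Math. \textbf{238} (2024).

\bibitem{ISG} D. Iftimie, T. C. Sideris, and P. Gamblin, \emph{On the evolution of compactly supported planar vorticity}, Comm. Partial Differential Equations \textbf{24} (1999).

\bibitem{Is13} P. Isett, \emph{Regularity in time along the coarse scale flow for the incompressible Euler equations}, arXiv:1307.0565.

\bibitem{Is18} P. Isett, \emph{A proof of Onsager's conjecture}, Ann. of Math. \textbf{188} (2018).

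\bibitem{Ka} T. Kato, \emph{Perturbation theory for linear operators}, 2nd ed., Springer, 1976.

\bibitem{LMP} S. Lanthaler, S. Mishra, and C. Par\'es-Pulido, \emph{On the conservation of energy in two-dimensional incompressible flows}, Nonlinearity \textbf{34} (2021).

\bibitem{MP} C. Marchioro and M. Pulvirenti, \emph{Vortices and localization in Euler flows}, Comm. Math. Phys. \textbf{154} (1993).

\bibitem{Me} D. Meyer, \emph{Long time confinement of multiple concentrated vortices}, arXiv:2506.01477.

\bibitem{On} L. Onsager, \emph{Statistical hydrodynamics}, Nuovo Cimento \textbf{6}, Suppl. 2 (1949).

\bibitem{Sh} A. Shnirelman, \emph{On the $L^2$-instability and $L^2$-controllability of steady flows of an ideal incompressible fluid}, Journ\'ees \'Equations aux D\'eriv\'ees Partielles (1999).

\bibitem{Sz} L. Sz\'ekelyhidi Jr., \emph{Weak solutions to the incompressible Euler equations with vortex sheet initial data}, C. R. Math. Acad. Sci. Paris \textbf{349} (2011).

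\bibitem{SW} L. Sz\'ekelyhidi Jr. and E. Wiedemann, \emph{Young measures generated by ideal incompressible fluid flows}, Arch. Ration. Mech. Anal. \textbf{206} (2012).

\bibitem{We} F. Wegner, \emph{Bounds on the density of states in disordered systems}, Z. Phys. B \textbf{44} (1981).

\end{thebibliography}

\end{document}
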